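\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dt}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cEnd}{\mathcal End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Qcoh}{Qcoh}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Tilting on Kempf collapsings]{Tilting on Kempf collapsings and non-commutative crepant resolutions}
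\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the image of every crepant Kempf collapsing has a graded non-commutative crepant resolution, derived equivalent to the collapsing. There is no restriction on the group, the parabolic subgroup or the completely reducible bundle. The proof constructs one vector bundle on $G/P$ whose pull-back is tilting on all Kempf collapsings over $G/P$. The method also covers certain non-homogeneous bundles and non-linear contractions of flag varieties. As a consequence, the derived category of the zero locus of any regular section of a globally generated, completely reducible homogeneous bundle is the graded singularity category of an explicit non-commutative hypersurface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $P$ be a parabolic subgroup of a connected complex reductive group $G$, and let $V$ be a completely reducible $P$-submodule of a $G$-module. The projective morphism
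$$\rho: E=G\times_PV\longrightarrow C(E)=G\cdot V$$
is called a Kempf collapsing \cite{Ke}. Among the cones $C(E)$ are determinantal varieties, higher rank varieties, cones over flag varieties, and many orbit closures of the exceptional groups.

Two problems lead one to look for a bundle $\cT_0$ on $G/P$ whose pull-back to $E$ is a tilting bundle. The first is to find a non-commutative crepant resolution of $C(E)$, in the sense of Van den Bergh \cite{VdB2}, when $\rho$ is a crepant resolution. A commutative crepant resolution does not imply a non-commutative one in general \cite{Da}. The second comes from gauged Landau-Ginzburg models. Okonek and Teleman \cite{OT} show that such a $\cT_0$ yields an algebraic description of $D^b(\coh Z(s))$ for the regular sections $s$ of the dual bundle. The existence of $\cT_0$ is their standing assumption (A1).

So far $\cT_0$ has been found for particular families. Buchweitz, Leuschke and Van den Bergh treat determinantal varieties \cite{BLV}. Weyman and Zhao treat symmetric and skew-symmetric rank loci, and formulate the general problem \cite{WZ}. Local models of some flops are treated in \cite{Se}, \cite{DHKR}. These arguments rely on explicit bundles and Bott's theorem. The obvious candidate can fail: the pull-back of Kapranov's bundle to $T^*\Gr(2,4)$ is not tilting, and has to be modified (see \cite{TU}, \cite{Ts}).

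\subsection{Results}

We work over $\C$ and put $X=G/P$. In Definition \ref{def:pos} we introduce a class of vector bundles on $X$ which we call \emph{positive}. It contains all globally generated, completely reducible homogeneous bundles. It also contains every bundle with a finite left resolution by such bundles, with arbitrary differentials.

Let $\cE$ be a bundle on $X$ such that $\cE^\vee$ is positive, and let $\pi:E\to X$ be its total space. Put
$$R=\bigoplus_{m\geq0}H^0(X,S^m\cE^\vee),\qquad \kappa=\omega_X\otimes\det\cE^\vee,$$
so that $\omega_E=\pi^*\kappa$. Let $\rho:E\to\Spec R$ be the natural map. Every Kempf collapsing has this form (Lemma \ref{lm:cone}).

\begin{thmA}
There is a homogeneous vector bundle $\cT_0$ on $X$, independent of $\cE$, such that $\cT=\pi^*\cT_0$ is a tilting bundle on $E$. The graded algebra $\Lambda=\End_E(\cT)$ is finite over $R$, has finite global dimension, and
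$$D^b(\coh E)\simeq D^b(\mathrm{mod}\,\Lambda).$$
\end{thmA}

\begin{thmB}
If $\kappa$ is nef, then $\rho$ is birational, and $\Lambda$ is a graded non-commutative resolution of $R$ which is maximal Cohen-Macaulay over $R$. If $\kappa$ is trivial, then $R$ is Gorenstein and this resolution is crepant.

In particular, if a Kempf collapsing is a crepant resolution of $C(E)$, then $C(E)$ has a graded non-commutative crepant resolution, derived equivalent to $E$.
\end{thmB}

The resolution need not be a vector bundle, nor carry a group action:

\begin{thmC}
Let $R$ be a complete local Noetherian normal $\C$-algebra with residue field $\C$, and let $Y\to\Spec R$ be a projective resolution. Suppose that the reduced closed fibre is a flag variety $G/P$ with positive conormal bundle. Then $Y$ has a tilting bundle. If $R$ is Gorenstein and $Y$ is crepant, then $R$ has a non-commutative crepant resolution, derived equivalent to $Y$.
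\end{thmC}

All three theorems rest on the vanishing
$$H^i(X,\cT_0^\vee\otimes\cT_0\otimes\cF)=0\quad\text{for all $i>0$ and all positive $\cF$}$$
(Theorem \ref{th:van}). The fibre of $\cT_0$ is a $P$-module with two filtrations, one by standard modules and one by dual Demazure modules. By a theorem of Mathieu, filtrations of the second kind survive twisting by dominant characters. This lets us treat all the symmetric powers $S^m\cE^\vee$ without decomposing any of them.

Some condition on $\kappa$ is needed in Theorem B. The cone over a three-dimensional quadric is a Gorenstein image of a Kempf collapsing, and it has no non-commutative crepant resolution \cite{Da}. We make no claim for arbitrary $P$-submodules $V$, and we do not compare different collapsings with the same image.

\subsection{Applications}

Theorem A shows that assumption (A1) of \cite{OT} can be satisfied for every Kempf collapsing. Let $\cE^\vee$ be a globally generated, completely reducible homogeneous bundle with fibre $F$, and let $s$ be a regular section. We obtain (Theorem \ref{th:LG})
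$$D^b(\coh Z(s))\simeq D^{\rm gr}_{\rm sg}\Big(\big(\C[G]\otimes\End(T_0)\otimes S^\bullet F\big)^P\big/\langle s\rangle\Big).$$
The $P$-module $T_0$ depends only on $(G,P)$, and is built by finitely many universal extensions. No vanishing condition remains to be checked.

\subsection{Examples}

Section \ref{sec:ex} describes the non-commutative crepant resolutions which we obtain for the following families:
\begin{enumerate}[1.]
\item Matrices of bounded rank with isotropic image.
\item Cotangent bundles of Grassmannians and of the other cominuscule varieties.
\item Landau-Ginzburg models of Calabi-Yau and hyperk\"ahler zero loci.
\end{enumerate}

\subsection{Acknowledgments}

The deep input is the theory of modules over a Borel subgroup due to van der Kallen, Mathieu and Polo \cite{vdK1}, \cite{vdK2}, \cite{Ma}, \cite{Po}. Samokhin and van der Kallen \cite{SvdK} brought this theory to bear on $D^b(\coh G/P)$, and used it to construct full exceptional collections. The construction in section \ref{sec:tilt} is Ringel's construction of tilting modules \cite{Ri}, carried out for $P$. Tilting objects in a related highest weight category, on the Springer resolution, are studied in \cite{MR}. The passage from cohomology vanishing to non-commutative resolutions follows \cite{BLV}, \cite{WZ} and \cite{OT}.

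\section{Tilting modules for parabolic subgroups}

\subsection{Excellent filtrations}

Replacing $G$ by the simply connected cover of its derived group changes neither $X$ nor the bundles under consideration. So we assume that $G$ is semisimple and simply connected.

Fix a maximal torus, with weight lattice $\Pi$ and Weyl group $W$, contained in a Borel subgroup $B\subset P$. As in \cite{Ja}, the roots of $B$ are the negative roots. Let $W_P$ be the Weyl group of the Levi factor of $P$. Modules are rational, and finite dimensional unless they are coordinate rings. We write $\C_\lambda$ for the $B$-module given by $\lambda\in\Pi$, and $\cL(N)$ for the homogeneous bundle with fibre $N$.

Choose a $W$-invariant Euclidean norm on $\Pi\otimes\mathbb R$, and a total order on $\Pi$ such that
\begin{itemize}
\item $\mu<\lambda$ if $|\mu|<|\lambda|$;
\item $v\nu\leq w\nu$ if $\nu$ is dominant and $v\leq w$ in the Bruhat order.
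\end{itemize}
Every weight has finitely many predecessors, and $0$ is the smallest weight.

Write $\lambda=w\lambda^+$ with $\lambda^+$ dominant and $w$ minimal. Let $X_w\subset G/B$ be the closure of $BwB/B$. Put
$$\nabla(\lambda)=H^0(X_w,\cL(\C_{\lambda^+})).$$
Let $Q(\lambda)\subset\nabla(\lambda)$ be the submodule of sections which vanish on $X_w\setminus BwB/B$, and put $\Delta(\lambda)=Q(-\lambda)^\vee$. The module $\nabla(\lambda)$ is denoted by $P(\lambda)$ in the literature. A $B$-module is \emph{excellent} if it has a filtration whose quotients are of the form $\nabla(\lambda)$. A $P$-module is called excellent if it is excellent as a $B$-module.

We use the following known results. For (1)--(4) see \cite{vdK1} and \cite[Chapters 2 and 3]{vdK2}. Statement (5) is Mathieu's theorem \cite{Ma}; see also \cite[Chapter 5]{vdK2}. An account of the theory with the present sign conventions is in \cite{SvdK}.

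\begin{thm}\label{th:known}\leavevmode
\begin{enumerate}
\item The socle of $\nabla(\lambda)$ and the head of $\Delta(\lambda)$ are $\C_\lambda$. In both modules the weight $\lambda$ has multiplicity one, and all other weights are smaller.
\item $\Ext^i_B(\Delta(\lambda),\nabla(\mu))$ is $\C$ if $i=0$ and $\lambda=\mu$, and is zero otherwise.
\item A $B$-module $N$ is excellent if and only if $\Ext^1_B(\Delta(\lambda),N)=0$ for all $\lambda$. The regular representation $\C[B]$ has an exhaustive ascending filtration whose quotients are direct sums of modules $\nabla(\lambda)$.
\item For a parabolic subgroup $P'\supset B$ one has $R\Ind_B^{P'}\nabla(\lambda)=\nabla(\lambda')$, where $\lambda'$ is the largest element of $W_{P'}\lambda$.
\item If $N$ is excellent and $\nu$ is dominant, then $N\otimes\C_\nu$ is excellent.
\end{enumerate}
\end{thm}

By (4), the functor $\Ind_B^{P'}$ is exact on excellent modules and preserves them.

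\begin{dt}\label{def:pos}
A $P$-module $F$ is \emph{dominant} if the highest weights of its composition factors are dominant for $G$. A vector bundle $\cF$ on $X$ is \emph{positive} if there is an exact sequence
$$0\to\cL(F_l)\to\dots\to\cL(F_0)\to\cF\to0$$
with all $F_j$ dominant. The maps need not be equivariant.
\end{dt}

By the Borel-Weil-Bott theorem, $\cL(F)$ is globally generated and has no higher cohomology when $F$ is dominant. Hence positive bundles are globally generated. Conversely, if $F$ is completely reducible and $\cL(F)$ is globally generated, then $F$ is dominant. In particular nef line bundles on $X$ are positive.

\begin{lm}\label{lm:tensor}
A tensor product of positive bundles is positive.
\end{lm}

\begin{proof}
Let $\alpha$ be a simple root which is not a root of the Levi factor. Subtracting simple roots of the Levi factor from a weight does not decrease its pairing with $\alpha^\vee$. So $F$ is dominant if and only if $\langle\mu,\alpha^\vee\rangle\geq0$ for all such $\alpha$ and all weights $\mu$ of $F$. This condition is stable under tensor products. For positive bundles, take the tensor product of the resolutions.
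\end{proof}

\begin{lm}\label{lm:exc}
Let $N$ be an excellent $P$-module, $F$ a dominant $P$-module, and $V$ a $G$-module. Then $N\otimes F\otimes V$ is excellent.
\end{lm}

\begin{proof}
A simple $G$-module has the form $\nabla(\mu)$ with $\mu$ antidominant. So $V$ is excellent, and so is $\C_{\lambda^+}\otimes V$ by Theorem \ref{th:known}(5). By Theorem \ref{th:known}(4), $\nabla(\lambda)$ is obtained from $\C_{\lambda^+}$ by repeatedly inducing to a minimal parabolic subgroup and restricting to $B$. By the tensor identity, the same functors take $\C_{\lambda^+}\otimes V$ to $\nabla(\lambda)\otimes V$. This module is therefore excellent, and so is $N\otimes V$.

Excellent modules are closed under extensions, so we may assume that $F$ is simple. Then $F=\Ind_B^P\C_\nu$ with $\nu$ dominant, and
$$N\otimes V\otimes F=\Ind_B^P(N\otimes V\otimes\C_\nu)$$
is excellent by Theorem \ref{th:known}(5) and (4).
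\end{proof}

\subsection{Standard modules for $P$}

Let $\Pi_P$ be the set of weights which are the largest in their $W_P$-orbit. For $\lambda\in\Pi_P$ the $B$-module $\nabla(\lambda)$ is a $P$-module, by Theorem \ref{th:known}(4). The largest weight of a non-zero $P$-module lies in $\Pi_P$. For $\lambda\in\Pi$ define the $P$-module
$$D(\lambda)=\big(\Ind_B^P\Delta(\lambda)^\vee\big)^\vee.$$

\begin{lm}\label{lm:adj}
For every $P$-module $N$ and every $i$ one has
$$\Ext^i_P(D(\lambda),N)=\Ext^i_B(\Delta(\lambda),N).$$
Thus $N$ is excellent if and only if $\Ext^1_P(D(\lambda),N)=0$ for all $\lambda$. In that case $\Ext^i_P(D(\lambda),N)=0$ for all $\lambda$ and all $i>0$.
\end{lm}

\begin{proof}
By \cite[I.4.10]{Ja} we have $R^i\Ind_B^P\Delta(\lambda)^\vee=H^i(B,\Delta(\lambda)^\vee\otimes\C[P])$. The regular representation $\C[P]\simeq\Ind_B^P\C[B]$ has an ascending filtration by sums of modules $\nabla(\mu)$, by Theorem \ref{th:known}(3) and (4). Cohomology commutes with direct limits, so Theorem \ref{th:known}(2) gives $R^i\Ind_B^P\Delta(\lambda)^\vee=0$ for $i>0$. Frobenius reciprocity and the tensor identity now give
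$$H^i(P,D(\lambda)^\vee\otimes N)=H^i(B,\Delta(\lambda)^\vee\otimes N).$$
The other assertions follow from Theorem \ref{th:known}(2) and (3).
\end{proof}

\begin{lm}\label{lm:std}\leavevmode
\begin{enumerate}
\item If all weights of a $P$-module $N$ are $\leq\eta$, then $\Ext^1_P(D(\eta),N)=0$ and $\dim\Hom_P(D(\eta),N)=\dim N_\eta$.
\item If $\lambda\notin\Pi_P$, then $D(\lambda)=0$. If $\lambda\in\Pi_P$, then $\lambda$ is the largest weight of $D(\lambda)$, and it has multiplicity one.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\mu\leq\eta$. The module $\nabla(\mu)/\C_\mu$ does not have the weight $\eta$, so it receives no non-zero map from $\Delta(\eta)$. Together with Theorem \ref{th:known}(2), this gives $\Ext^1_B(\Delta(\eta),\C_\mu)=0$. Dually, the kernel of $\Delta(\mu)\to\C_\mu$ has no non-zero map to $\nabla(\eta)$, so $\Ext^1_B(\C_\mu,\nabla(\eta))=0$. By induction on the length, every $B$-module $N$ with weights $\leq\eta$ satisfies $\Ext^1_B(\Delta(\eta),N)=0$ and
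$$\dim\Hom_B(\Delta(\eta),N)=\dim N_\eta=\dim\Hom_B(N,\nabla(\eta)).$$
With Lemma \ref{lm:adj} this proves (1).

Suppose that $D(\lambda)\neq0$, and let $\eta\in\Pi_P$ be its largest weight. A $B$-linear map between $P$-modules is $P$-linear. Therefore
$$\dim D(\lambda)_\eta=\dim\Hom_P(D(\lambda),\nabla(\eta))=\dim\Hom_B(\Delta(\lambda),\nabla(\eta)).$$
So $\eta=\lambda$, and the multiplicity is one. Conversely, if $\lambda\in\Pi_P$, then $D(\lambda)\neq0$ because $\Hom_P(D(\lambda),\nabla(\lambda))=\C$.
\end{proof}

\subsection{Tilting modules}\label{sec:tilt}

We call a $P$-module \emph{tilting} if it is excellent and has a filtration by $P$-submodules with quotients of the form $D(\mu)$.

\begin{prop}\label{pr:tilt}
For every $\lambda\in\Pi_P$ there is a tilting module $T(\lambda)\supset D(\lambda)$ such that $T(\lambda)/D(\lambda)$ is filtered by modules $D(\mu)$ with $\mu<\lambda$.
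\end{prop}

\begin{proof}
Let $\lambda=\lambda_0>\lambda_1>\dots>\lambda_l$ be the elements of $\Pi_P$ which are $\leq\lambda$. Put $N_0=D(\lambda)$, and define $N_j$ as the universal extension
$$0\to N_{j-1}\to N_j\to D(\lambda_j)\otimes\Ext^1_P(D(\lambda_j),N_{j-1})\to0.$$
The Ext group is finite dimensional \cite[II.4.10]{Ja}.

We claim that $\Ext^1_P(D(\mu),N_j)=0$ for all $\mu\in\Pi_P$ with $\mu\geq\lambda_j$. Lemma \ref{lm:std} gives $\Ext^1_P(D(\mu),D(\lambda_j))=0$ for these $\mu$, which settles the case $j=0$. For $j>0$ it shows that $\Ext^1_P(D(\mu),N_j)$ is the cokernel of the connecting map into $\Ext^1_P(D(\mu),N_{j-1})$. If $\mu>\lambda_j$, the latter group vanishes by induction. If $\mu=\lambda_j$, the connecting map is surjective by construction. This proves the claim.

Since $D(\mu)=0$ for $\mu\notin\Pi_P$, the module $T(\lambda)=N_l$ is excellent by Lemma \ref{lm:adj}.
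\end{proof}

Note that $T(0)$ is the trivial module. Let $n=\dim X$, and let $\varpi$ be a character of $P$ such that $\cO(1)=\cL(\C_\varpi)$ is very ample. Define
\begin{equation}\label{eq:T0}
T_0=\bigoplus_{\lambda\in\Pi_P,\ \lambda\leq n\varpi}T(\lambda),\qquad \cT_0=\cL(T_0).
\end{equation}

\begin{prop}\label{pr:gen}
The bundle $\cT_0$ has $\cO_X$ as a direct summand, and it classically generates $D^b(\coh X)$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the thick subcategory generated by $\cT_0$. By Proposition \ref{pr:tilt} and induction, $\mathcal C$ contains $\cL(D(\lambda))$ for all $\lambda\leq n\varpi$.

We show by induction on $\eta\leq n\varpi$ that $\mathcal C$ contains $\cL(N)$ for every $P$-module $N$ with weights $\leq\eta$. We may assume that $N$ is simple with largest weight $\eta$. By Lemma \ref{lm:std} there is a surjection $D(\eta)\to N$, and its kernel has weights $<\eta$. This gives the induction step.

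Hence $\mathcal C$ contains $\cO,\cO(1),\dots,\cO(n)$. These bundles classically generate $D^b(\coh X)$ \cite[Theorem 4]{Or}.
\end{proof}

The next lemma is needed only for Theorem C.

\begin{lm}\label{lm:cover}
Every excellent $P$-module $N$ is a quotient of a tilting module, with excellent kernel.
\end{lm}

\begin{proof}
If $\Hom_P(D(\mu),N)\neq0$, then $\mu$ is a weight of $N$, by Lemma \ref{lm:adj} and Theorem \ref{th:known}(1). Let $T$ be the sum of the modules $T(\mu)\otimes\Hom_P(T(\mu),N)$ over these finitely many $\mu$. Let $K$ and $N'$ be the kernel and the image of the evaluation map $T\to N$.

Since $\Ext^1_P(T(\mu)/D(\mu),N)=0$, every map $D(\mu)\to N$ extends to $T(\mu)$, and so factors through $T$. Hence $\Hom_P(D(\mu),T)$ surjects onto
$$\Hom_P(D(\mu),N')=\Hom_P(D(\mu),N).$$
As $T$ is excellent, it follows that $\Ext^1_P(D(\mu),K)=0$ for all $\mu$. So $K$ is excellent. Then $\Ext^1_P(D(\mu),N')=\Ext^2_P(D(\mu),K)=0$, and therefore $\Hom_P(D(\mu),N/N')=0$ for all $\mu$. By Lemma \ref{lm:std}(1) we get $N'=N$.
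\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{th:van}
Let $T$ be a tilting $P$-module, $N$ an excellent $P$-module, and let $\cF$, $\cF'$ be positive bundles on $X$. Then
$$H^i\big(X,\cL(T)^\vee\otimes\cL(N)\otimes S^m\cF\otimes\cF'\big)=0\qquad\forall i>0,\ \forall m\geq0.$$
\end{thm}

\begin{proof}
The bundle $S^m\cF\otimes\cF'$ is a direct summand of $\cF^{\otimes m}\otimes\cF'$, which is positive by Lemma \ref{lm:tensor}. A sheaf with a finite left resolution by sheaves without higher cohomology has no higher cohomology. So it suffices to show that the $G$-modules
$$H^i=H^i\big(X,\cL(T^\vee\otimes N\otimes F)\big)$$
vanish for $i>0$ when $F$ is dominant.

Let $V$ be a $G$-module. Since $G$ is linearly reductive, Frobenius reciprocity gives
$$(H^i\otimes V)^G=H^i(P,T^\vee\otimes N\otimes F\otimes V)=\Ext^i_P(T,N\otimes F\otimes V).$$
The module $T$ is filtered by modules $D(\mu)$, and $N\otimes F\otimes V$ is excellent by Lemma \ref{lm:exc}. By Lemma \ref{lm:adj} the right hand side vanishes for $i>0$. As $V$ is arbitrary, $H^i=0$.
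\end{proof}

\section{Non-commutative resolutions}

\subsection{Graded tilting on vector bundles}

Let $Y$ be a regular scheme, projective over a Noetherian $\C$-algebra $R$ which is finitely generated or complete local. A vector bundle $\cT$ on $Y$ is a \emph{tilting bundle} if it generates $D(\Qcoh Y)$ and $\Ext^i(\cT,\cT)=0$ for $i>0$. Then $\Lambda=\End_Y(\cT)$ is finite over $R$, and $R\Hom(\cT,-)$ is an equivalence $D^b(\coh Y)\simeq D^b(\mathrm{mod}\,\Lambda)$. Since $Y$ is regular, $\Lambda$ has finite global dimension (see \cite[Theorem 7.6]{HVdB}, \cite[section 3]{TU}).

Let $\cE^\vee$ be positive, and put $H=H^0(X,\cE^\vee)$. Since $\cE^\vee$ is globally generated, $E$ is a subbundle of $X\times H^\vee$, so it is projective over $H^\vee$. Denote its image by $C(E)$. The ring $R=H^0(E,\cO_E)$ is a normal domain, finite over $S^\bullet H$, and $\rho:E\to\Spec R$ is projective with connected fibres.

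\begin{lm}\label{lm:cone}
If $\cE^\vee=\cL(F)$ with $F$ dominant and completely reducible, then $\Spec R=C(E)$. Every Kempf collapsing is the map $\rho$ for such an $F$.
\end{lm}

\begin{proof}
This is well known (compare \cite{Ke}). Let $U$ be the unipotent radical of $P$. If $F'$ is dominant and completely reducible, evaluation at the base point identifies the $U$-coinvariants of $H^0(X,\cL(F'))$ with $F'$. Hence $S^mH\to R_m$ is surjective on $U$-coinvariants. A non-zero $G$-module has non-zero coinvariants, so $S^mH\to R_m$ is surjective.

Now let $V$ be a completely reducible $P$-submodule of a $G$-module $V'$. Then $\cL(V^\vee)$ is generated by $V'^\vee$, so $F=V^\vee$ is dominant. By the same argument $V'^\vee\to H$ is surjective. Thus $H^\vee\subset V'$ and $G\cdot V=C(E)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\cT_0$ be the bundle (\ref{eq:T0}). It generates $D(\Qcoh X)$ by Proposition \ref{pr:gen}. Since $\pi$ is affine, $\pi_*$ kills no non-zero complex. By adjunction $\cT=\pi^*\cT_0$ generates $D(\Qcoh E)$. Moreover
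$$\Ext^i_E(\cT,\cT)=\bigoplus_{m\geq0}H^i(X,\cT_0^\vee\otimes\cT_0\otimes S^m\cE^\vee),$$
and this vanishes for $i>0$ by Theorem \ref{th:van}. For $i=0$ the formula defines the grading of $\Lambda$.
\end{proof}

\subsection{Graded crepant resolutions}

Let $R$ be a normal Noetherian domain. A \emph{non-commutative resolution} of $R$ is an algebra $\End_R(M)$ of finite global dimension, where $M\neq0$ is a finitely generated reflexive $R$-module. It is \emph{crepant} if $R$ is Gorenstein and $\End_R(M)$ is a maximal Cohen-Macaulay (MCM) $R$-module \cite{VdB2}. The following criterion is standard (see \cite{BLV}, \cite{WZ}, \cite{OT}).

\begin{lm}\label{lm:nc}
Let $\rho:Y\to\Spec R$ be a projective resolution, with $R$ normal. Let $\cT$ be a tilting bundle on $Y$ which has $\cO_Y$ as a direct summand. Suppose that
$$H^i(Y,\cEnd(\cT)\otimes\omega_Y)=0\qquad\forall i>0.$$
Then $\Lambda=\End_Y(\cT)$ is MCM, and it is a non-commutative resolution of $R$. If $\omega_Y\simeq\cO_Y$, it is crepant.
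\end{lm}

\begin{proof}
Let $d=\dim R$, and let $\omega_R^\bullet$ be the dualizing complex with $\rho^!\omega_R^\bullet=\omega_Y[d]$. We have $R\Gamma(Y,\cEnd(\cT))=\Lambda$, and the bundle $\cEnd(\cT)$ is self-dual. Grothendieck duality gives
$$R\Hom_R(\Lambda,\omega_R^\bullet)=R\Gamma(Y,\cEnd(\cT)\otimes\omega_Y)[d].$$
This complex is concentrated in degree $-d$, so $\Lambda$ is MCM. So are its direct summands $R$ and $M=H^0(Y,\cT)$.

Since $R$ is normal, $\Lambda$ and $M$ are reflexive, and $\rho$ is an isomorphism over the complement of a closed set of codimension $\geq2$. The natural map $\Lambda\to\End_R(M)$ is a map of reflexive modules which is bijective on that complement. Hence it is bijective. Finally, duality gives $\omega_R=H^0(Y,\omega_Y)$, so $R$ is Gorenstein if $\omega_Y\simeq\cO_Y$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that $\kappa$ is nef. Then it is positive, and in particular globally generated.

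Let $\Phi$ be a general fibre of $\rho$. It is smooth, projective and connected. Since $\cO_E$ is a direct summand of $\cT$, Theorem A gives $R^i\rho_*\cO_E=0$ for $i>0$. By generic base change, $H^i(\Phi,\cO_\Phi)=0$ for $i>0$. On the other hand $\omega_\Phi\simeq\pi^*\kappa|_\Phi$ has a non-zero section, so $H^{\dim\Phi}(\Phi,\cO_\Phi)\neq0$. Thus $\Phi$ is a point, and $\rho$ is birational.

Theorem \ref{th:van}, applied with $\cF=\cE^\vee$ and $\cF'=\kappa$, gives
$$H^i(E,\cEnd(\cT)\otimes\omega_E)=\bigoplus_{m\geq0}H^i(X,\cT_0^\vee\otimes\cT_0\otimes S^m\cE^\vee\otimes\kappa)=0\qquad\forall i>0.$$
The first part of the theorem now follows from Lemma \ref{lm:nc}.

Let $\rho$ be a Kempf collapsing which is a crepant resolution. By Lemma \ref{lm:cone} we have $C(E)=\Spec R$. The invertible graded $R$-module $\omega_R$ is free, because $R_0=\C$. So $\pi^*\kappa=\rho^*\omega_R$ is trivial. Restricting to the zero section shows that $\kappa$ is trivial, and the first part applies.
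\end{proof}

\subsection{Contractions of flag varieties}

\begin{proof}[Proof of Theorem C]
Let $X=G/P$ be the reduced closed fibre, $n$ its dimension, $\mathcal I$ its ideal sheaf, and $\cF=\mathcal I/\mathcal I^2$. Since $X$ and $Y$ are regular, $\mathcal I^m/\mathcal I^{m+1}=S^m\cF$. The $\mathcal I$-adic completion of $Y$ is its completion along the closed fibre. So Grothendieck's existence theorem and the theorem on formal functions apply to it. Theorem \ref{th:van} has the following two consequences.
\begin{enumerate}[(a)]
\item If $T$ is a tilting module, then $\cL(T)$ extends to a vector bundle on $Y$. Indeed, the successive obstructions lie in the groups $H^2(X,\cEnd(\cL(T))\otimes S^m\cF)=0$.
\item Let $\cU$ and $\cK$ be vector bundles on $Y$ extending $\cL(T)$ and $\cL(N)$, with $T$ tilting and $N$ excellent. Then $\Ext^i_Y(\cU,\cK)=0$ for $i>0$, and every map $\cL(T)\to\cL(N)$ lifts to a map $\cU\to\cK$.
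\end{enumerate}

Let $\cK$ be a vector bundle on $Y$ extending $\cL(N)$, with $N$ excellent. Choose a surjection $T\to N$ as in Lemma \ref{lm:cover}. By (a) and (b) it lifts to a map $\cU\to\cK$. This map is surjective, because all closed points of $Y$ lie on $X$. Its kernel is again a vector bundle extending the bundle of an excellent module, so the construction can be repeated.

Let $\cA$ be a very ample line bundle on $Y$. For $k\geq0$ the bundle $\cA^k|_X$ is defined by a dominant character, which is an excellent module. We obtain exact sequences of vector bundles
$$0\to\cK_k\to\cU_{k,n}\to\dots\to\cU_{k,0}\to\cA^k\to0,$$
where each $\cU_{k,j}$ extends the bundle of a tilting module. The fibres of $Y\to\Spec R$ have dimension $\leq n$, so $\Ext^{n+1}_Y(\cA^k,\cK_k)=0$. Hence $\cA^k$ is a direct summand of the complex $\cU_{k,\bullet}$ in the derived category.

The bundles $\cA^k$ with $0\leq k\leq n$ generate $D(\Qcoh Y)$ \cite[Lemma 3.2.2]{VdB1}. Therefore
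$$\cT=\cO_Y\oplus\bigoplus_{0\leq k,j\leq n}\cU_{k,j}$$
is a generator, and by (b) it is a tilting bundle. If $R$ is Gorenstein and $Y$ is crepant, then $\omega_Y\simeq\cO_Y$ and Lemma \ref{lm:nc} applies.
\end{proof}

\subsection{Geometric applications}

\subsubsection{An algebraic description of the derived category of a zero locus}

For a graded Noetherian algebra $A$, let $D^{\rm gr}_{\rm sg}(A)$ be the quotient of the bounded derived category of finitely generated graded $A$-modules by the perfect complexes.

We use the main theorem of \cite{OT}, which builds on the theorem of Isik and Shipman. Let $\pi:E\to X$ be a subbundle of a trivial bundle $X\times H^\vee$ over a smooth projective variety. Let $\cT_0$ be a vector bundle which classically generates $D^b(\coh X)$, and suppose that $\pi^*\cT_0$ is tilting, with endomorphism algebra $\Lambda$. The theorem states that
$$D^b(\coh Z(s))\simeq D^{\rm gr}_{\rm sg}(\Lambda/s\Lambda)$$
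for every $s\in H$ which defines a regular section of the dual bundle.

\begin{thm}\label{th:LG}
Let $s$ be a regular section of a positive bundle $\cE^\vee$ on $G/P$, and let $\Lambda$ be the algebra of Theorem A. Then
$$D^b(\coh Z(s))\simeq D^{\rm gr}_{\rm sg}(\Lambda/s\Lambda).$$
If $\cE^\vee=\cL(F)$, then
$$\Lambda=\big(\C[G]\otimes\End(T_0)\otimes S^\bullet F\big)^P,$$
graded by the degree in $S^\bullet F$. Here $P$ acts on $\C[G]$ by right translations, and $s\in(\C[G]\otimes F)^P$ is central of degree one.
\end{thm}

\begin{proof}
The hypotheses of the quoted theorem hold by Proposition \ref{pr:gen} and Theorem A. The formula for $\Lambda$ follows from $H^0(X,\cL(N))=(\C[G]\otimes N)^P$.
\end{proof}

\subsubsection{Some concrete examples}\label{sec:ex}

In each case $\cE^\vee$ is completely reducible and globally generated, so we only have to compute $\kappa$. We write $\mathcal S$ for the tautological subbundle of a Grassmannian.

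\begin{enumerate}[1.]
\item \emph{Matrices with isotropic image.} Let $X$ be the Grassmannian of isotropic $k$-planes in a symplectic space $\C^N$, and let $\cE=\mathcal S^{\oplus m}$. Then $C(E)$ is the variety of linear maps $\C^m\to\C^N$ of rank $\leq k$ with isotropic image. We have $\omega_X=(\det\mathcal S)^{N-k+1}$. By Theorem B, $C(E)$ has an MCM non-commutative resolution for $m\geq N-k+1$, and a crepant one for $m=N-k+1$.

For an orthogonal space and $2k<N$ we have $\omega_X=(\det\mathcal S)^{N-k-1}$. The same statements hold with $N-k-1$ in place of $N-k+1$.

\item \emph{Cotangent bundles.} Let $X$ be cominuscule: a Grassmannian, a quadric, a Lagrangian Grassmannian, a spinor variety, $E_6/P_1$ or $E_7/P_7$. Its tangent bundle is irreducible, and $\kappa$ is trivial for $\cE=\Omega^1_X$. So the pull-back of $\cT_0$ is a tilting bundle on $T^*X$. It gives a non-commutative crepant resolution of the corresponding nilpotent orbit closure.

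Tilting bundles on $T^*X$ can also be obtained by quantization in positive characteristic \cite{Ka}. Explicit ones on $T^*\Gr(2,N)$ are constructed in \cite{Ts}. The bundle found here is defined in characteristic zero and is pulled back from $X$.

\item \emph{Zero loci with trivial canonical bundle.} By adjunction $\omega_{Z(s)}=\kappa|_{Z(s)}$. Thus the Calabi-Yau condition $\det\cE\simeq\omega_X$ is exactly the crepancy condition of Theorem B. For every such model, in any Dynkin type, $D^b(\coh Z(s))$ is the graded singularity category of a hypersurface in a non-commutative crepant resolution.

The bundle $S^3\mathcal S$ on $\Gr(2,6)$ gives the Beauville-Donagi fourfolds, which were treated in \cite{OT} by a Borel-Weil-Bott computation. The bundle $\bigwedge^3\mathcal S$ on $\Gr(6,10)$ gives the Debarre-Voisin fourfolds.
\end{enumerate}

\end{document}
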